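\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\fV}{\mathfrak V}\newcommand{\fY}{\mathfrak Y}
\newcommand{\fD}{\mathfrak D}\newcommand{\fE}{\mathfrak E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
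\newcommand{\TT}{\mathbb T}\newcommand{\bA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\bJ}{\mathbf J}
\newcommand{\bd}{\mathsf b}
\newcommand{\br}[1]{\left\langle#1\right\rangle}

\title[Quantum cohomology of discrepant resolutions]
{Quantum Cohomology of Discrepant Resolutions of Quotient Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G\subset GL_N(\CC)$ be any finite group, and let $\cY$ be any
$\CC^*$-equivariant projective orbifold resolution of $\CC^N/G$ with nonnegative
discrepancies. We prove that, after extending scalars, the equivariant quantum
$D$-module of $[\CC^N/G]$ is an explicit quotient of the algebraic part of that of
$\cY$. If $-K_\cY$ is nef, an $I$-function of $[\CC^N/G]$ is the asymptotic
expansion of a linear image of an $I$-function of $\cY$. Acosta and Shoemaker proved
the latter statement for a single toric blowup. The proof rests on an identity valid
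for discrepancies of any sign: at integral values of the equivariant parameter, one
component of each $I$-function terminates, and the two polynomials agree.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $G\subset GL_N(\CC)$ be a finite group. The variety $V=\CC^N/G$ can be made
smooth by passing to the stack $\cX=[\CC^N/G]$, or by choosing a resolution
$f:\cY\to V$. When $f$ is crepant, the relation between the two Gromov--Witten
theories is the subject of the crepant resolution conjecture \cite{BG,CR}. Many
quotients have no crepant resolution, and our concern is the discrepant case.

\subsection{Discrepant resolutions}

\subsubsection{Earlier work}
Following an idea from \cite{A}, Acosta and Shoemaker \cite{AS1} treated the case in
which $G$ is a group of diagonal symmetries of a Fermat polynomial and $f$ is one
weighted blowup of the origin. For positive discrepancy they showed that the
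$I$-function of $\cX$ is the asymptotic expansion of a linear image of the
$I$-function of $\cY$. For negative discrepancy the roles are exchanged.

This was extended to toric wall-crossings in \cite{AS2}, and Iritani \cite{I1}
decomposed the quantum $D$-modules in that setting. Outside toric geometry there are
decomposition theorems for blowups along smooth centers \cite{I2}, and related results
for standard flips \cite{SS} and simple GIT wall-crossings \cite{GYY}. For nonabelian
$G$ there are results on particular crepant resolutions, such as those of type $D$
\cite{Hu,BM}. All of these use an explicit description of the birational map. A
general resolution of $\CC^N/G$ has no such description.

\subsubsection{The general case}
We allow $G$ to be arbitrary and $\cY$ to be any $\CC^*$-equivariant projective
resolution, possibly an orbifold. We call such a $\cY$ a \emph{model}
(Definition~\ref{d:model}). Write $K_\cY=f^*K_\cX+\sum_i\kappa_iE_i$, the sum being
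over the exceptional divisors. We use only the part of the cohomology of $\cY$ spanned
by algebraic cycles.

\begin{theorem}[see Theorem~\ref{t:main}]\label{t:A}
If all $\kappa_i\ge0$, the quantum cohomology of $\cY$ determines that of $\cX$.
After a change of variables and an extension of scalars, the big equivariant quantum
$D$-module of $\cX$ is the quotient of that of $\cY$ by an explicit submodule.
\end{theorem}

If $G$ contains no reflections and $V$ has canonical singularities, for instance if
$G\subset SL_N(\CC)$, this applies to \emph{every} equivariant projective resolution.
Neither convergence of quantum cohomology nor positivity of $-K_\cY$ is assumed.
Comparing ranks gives an inequality of the kind predicted by Kawamata's conjectures on
derived categories \cite{Ka}.

\begin{corollary}\label{c:rank}
If all $\kappa_i\ge0$, the dimension of the even cohomology of the inertia stack of
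$\cY$ is at least the number of conjugacy classes of $G$.
\end{corollary}

The sign hypothesis cannot be dropped from either statement, as the resolution
$\mathrm{Tot}(\cO_{\PP^1}(-3))\to\CC^2/\ZZ_3$ shows. When $-K_\cY$ is nef, which
forces $\kappa_i\ge0$, the correspondence takes the analytic form of \cite{AS1}.

\begin{theorem}[see Theorem~\ref{t:asymp}]\label{t:B}
If $-K_\cY$ is $f$-nef, there are big $I$-functions $I^\cY$ and $I^\cX$ and a
surjective linear map $L$ such that $L\cdot I^\cY\sim I^\cX$.
\end{theorem}

For the blowups of \cite{AS1} this is the existence statement of Theorem~5.1 there,
except that our $I$-functions are constructed geometrically.

For $\kappa_i\le0$ we fall short of the expected statement. We prove that \emph{one
component} of $I^\cY$ is the asymptotic expansion of a linear image of $I^\cX$
(Theorem~\ref{t:neg}). We do not obtain the other components, so this does not
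supersede \cite[Theorem~5.8]{AS1}. All our results are in genus zero, and we make no
claim about pairings.

\subsection{How are the two theories compared?}
Let $\lambda$ be the equivariant parameter. Restrict an $I$-function to the limit
point of a general $\CC^*$-orbit, and set $\lambda=kz$ with $k$ a positive integer. The
result is the equivariant volume of a space of polynomial curves with prescribed
general leading term. No such curve lies inside the locus where $\cX$ and $\cY$
differ, and this lets us compare the two volumes.

We find that, for any model and any signs of the $\kappa_i$, both series
\emph{terminate} and give the same polynomial (Theorem~\ref{t:term}). When all
$\kappa_i\ge0$, these polynomials generate the whole quantum $D$-module of $\cX$.

\subsection{Sources of the method}
The groupoid of Section~\ref{ss:newton} is a variant of Drinfeld's Newton groupoid
\cite{D}, and the space $\cZ$ is his space of maps to a ``pointy stack''. Its
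factorization is modelled on that of Zastava spaces \cite{FM}. Comparing virtual
classes by mapping the target to an Artin stack is the strategy of Abramovich and Wise
\cite{AW}. We also use Yasuda's twisted jets \cite{Y}, Brion's presentation of
equivariant Chow groups \cite{Br}, and Givental's localization on graph spaces
\cite{Gi1}. The flow in Section~\ref{ss:cycles} imitates gauge equivalence of
Maurer--Cartan elements.

McLean \cite{McL} compared birational Calabi--Yau manifolds through a common affine
open set, using Floer theory. The birational behavior of invariants with a point
insertion is studied by other means in \cite{HSY}.

\section{An example}
Take $\cX=[\CC^3/\ZZ_2]$ and $\cY=\mathrm{Tot}(\cO_{\PP^2}(-2))$, as in
\cite[Section~2]{AS1}. The exceptional divisor has class $E=2\lambda-2H$. Up to a
common factor and the sign of $\lambda$, the $I$-functions used there are
\begin{align*}
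I^\cY&=y^{E/z}\sum_{n\ge0}y^{-2n}
 \frac{\prod_{l=0}^{2n-1}(E-lz)}{\prod_{l=1}^n(H+lz)^3},\\
I^\cX&=\sum_{j=0,1}\sum_{n\ge0}\frac{y^{2n+j}}{(2n+j)!\,z^{2n+j}}
 \prod_{l=0}^{n-1}\bigl(\lambda-(j/2+l)z\bigr)^3\,\mathbf 1_j .
\end{align*}

\textbf{Step 1:} \emph{Both series terminate.} Set $H=0$, $\mathbf 1_1=0$,
$\mathbf 1_0=1$ and $\lambda=kz$. Only the terms with $n\le k$ survive. Reversing the
order of summation in $I^\cY$ gives
\[
\frac{I^\cY}{(2k)!\,z^{2k}}=\frac{I^\cX}{k!^3z^{3k}}
=\sum_{n=0}^k\frac{y^{2n}}{(2n)!\,z^{2n}\cdot(k-n)!^3z^{3(k-n)}}=:P_k .
\]

\textbf{Step 2:} \emph{The coefficients are volumes.} Consider the maps
$\bA^1\to\CC^3/\ZZ_2$ of the form $\sqrt{g(s)}\,(h_1(s),h_2(s),h_3(s))$, with $g$ monic
of degree $2n$ and each $h_i$ monic of degree $k-n$. The coefficient of $y^{2n}$ is
the equivariant volume of this space under rotation of $s$. The roots of $g$ are
orbifold points for $\cX$, and intersections with $E$ for $\cY$.

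\textbf{Step 3:} \emph{Extend scalars.} The $P_k$ satisfy the third order equation
of $\cY$. They also satisfy the second order equation of $\cX$, whose coefficients
are power series in $y$. Over a ring containing these coefficients, the rank three
module of $\cY$ therefore maps onto the rank two module of $\cX$.

In general there are no formulas, and we turn Step~2 into a definition.

\section{Gromov--Witten theory}
We refer to \cite{AGV} for orbifold Gromov--Witten invariants.

\subsection{Notation}
Let $T=\CC^*$ act linearly on $\CC^N$ with positive weights, commuting with $G$.

\begin{definition}\label{d:model}
A \emph{model} is a smooth separated Deligne--Mumford stack $\cY$ with a $T$-action
and an equivariant proper birational morphism $f:\cY\to V$. We require that its coarse
space be projective over $V$, and that $\cY\cong\cX$ over the complement of a closed
subset of $V$ of codimension at least two.
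\end{definition}

Let $E_1,\dots,E_m$ be the exceptional prime divisors. We regard $K_\cX$ as a
$\QQ$-divisor on $V$ and define the $\kappa_i$ as above. The stack $\cX$ is itself a
model, with $m=0$. Since $V$ is $\QQ$-factorial, there is an $f$-ample divisor
$A=-\sum a_iE_i$, where the $a_i$ are sufficiently divisible positive integers.

Introduce variables $y_i$ of degree $-\kappa_i$, and take the Novikov variable of a
curve class $\beta$ to be
\[
Q^\beta=\prod_iy_i^{E_i\cdot\beta},\qquad \deg Q^\beta=-K_\cY\cdot\beta .
\]
We use half the usual Chen--Ruan degree, and $\deg\lambda=\deg z=1$. \emph{All rings
of series are graded}: their elements are finite sums of homogeneous series.

Let $W$ be a $T$-invariant integral closed substack of the rigidified inertia stack.
Write $[W]\in H^*_{CR,T}(\cY)$ for the class whose insertion requires a marking to map
to $W$. Let $H(\cY)$ be the $\CC[\lambda]$-span of these classes. It is the image of
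the equivariant Chow group, since that group is generated by invariant cycles
\cite{Br}. By the Bia\l ynicki-Birula decomposition the inertia stack is equivariantly
formal. So $H(\cY)$ is free, of rank at most the dimension of the even cohomology of
the inertia stack. For $\cX$ we have $H(\cX)=H^*_{CR,T}(\cX)$, with a basis indexed by
conjugacy classes.

\subsection{Quantum cohomology}
Let $x=(x_1,\dots,x_l)$ be graded variables, and put $\Lambda=\CC[\lambda,z][[Q,x]]$.
Let $\fm_j$ be the ideal of series whose monomials $Q^\beta x^b$ all satisfy
$A\cdot\beta+|b|\ge j$, and put $\fm=\fm_1$.

Let $\tau\in\fm H(\cY)$ have degree one and be independent of $z$. Evaluation maps are
proper and virtual classes are algebraic, so the quantum product $*_\tau$ preserves
$M_\cY=\Lambda\otimes_{\CC[\lambda]}H(\cY)$. The \emph{quantum $D$-module} is $M_\cY$
with the operators
\[
\nabla_\partial=z\partial+\Bigl(\partial\tau+\sum_iE_i\,\partial\log y_i\Bigr)*_\tau,
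\qquad \partial=y_i\partial_{y_i}\ \text{ or }\ \partial_{x_j}.
\]

\subsection{Generating functions}
Let $\{\phi_a\}$ and $\{\phi^a\}$ be dual bases of localized equivariant cohomology,
and let $y^{E/z}=\prod y_i^{E_i/z}$. The fundamental solution
\[
\bJ_\tau(\alpha)=y^{E/z}\Bigl(\alpha+\sum_{a,n,\beta}\frac{Q^\beta}{n!}
\br{\frac{\phi_a}{z-\psi},\alpha,\tau,\dots,\tau}_{0,n+2,\beta}\phi^a\Bigr)
\]
satisfies $z\partial\circ\bJ_\tau=\bJ_\tau\circ\nabla_\partial$. By localization, the
coefficients of the series in parentheses are rational in $\lambda$ and $z$. For $\cX$
they lie in $\CC[\lambda,z^{-1}]$.

\begin{definition}
An \emph{$I$-function} is a series $I=\bJ_\tau(\Upsilon)$, where $\Upsilon\in M_\cY$
has degree zero and $\Upsilon\equiv1$ modulo $\fm$. It is \emph{big} if $1$ and the
coefficients in $\tau$ of some of the variables $x_j$ form a basis of $H(\cY)$.
\end{definition}

If $I$ is big, then $\Upsilon$ and the corresponding $\nabla_{\partial_{x_j}}\Upsilon$
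form a basis of $M_\cY$. Indeed, modulo $\fm$ their determinant is a polynomial of
degree zero in $\lambda,z$, and it equals $1$ at $z=0$. As in
\cite[Section~3.3]{AS1}, Birkhoff factorization then recovers $\tau$ and $\bJ_\tau$
from $I$.

\begin{notation}\label{n:o}
Let $p\in V$ be a general point. The integer $k>0$ is always taken sufficiently
divisible, so that $s\mapsto s^k\cdot p$ extends to a map $u_0:\bA^1\to\cY$. Put
$o=u_0(0)$. Since $p$ is general, the weights $\omega_1,\dots,\omega_N$ of $T_o\cY$ are
nonnegative. Set
\[
C_k^\cY=\prod_j\frac1{(k\omega_j)!\,z^{k\omega_j}} .
\]
We write $o^*$ for restriction to $o$, extended by zero on the twisted sectors.
\end{notation}

\section{Models of $[\CC^N/G]$ and their $I$-functions}

Fix a model $\cY$. Everything in this section applies equally to $\cX$.

\subsection{A local description of the spaces}\label{ss:newton}
Choose a finite map $\varphi:V\to\bA^N$ given by homogeneous functions. Choose a
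nonconstant weighted homogeneous polynomial $\Delta$ on $\bA^N$ such that, over
$U=\{\Delta\ne0\}\subset V$, the map $\varphi$ is \'etale and both $\cX$ and $\cY$ are
isomorphic to $U$.

Let $\cW$ be the set of substacks $W$ as above that lie over $\{\Delta=0\}$. After
multiplying $\Delta$ by a suitable polynomial, $H(\cY)$ has a basis consisting of $1$
and classes $[W]$ with $W\in\cW$. We arrange the same for $\cX$.

\begin{proposition}\label{p:newton}
There are an integer $c\geq1$, an algebraic stack $\fV$ of finite type with affine
diagonal, and a $T$-equivariant smooth surjection $V\to\fV$, with the following
properties.
\begin{enumerate}
\item The divisor $\{\Delta=0\}$ descends to a Cartier divisor $\fD$, and
$\fV\setminus\fD$ is a point. The stabilizers along $\fD$ are vector groups.
\item The model $\cY$ descends to a smooth stack $\fY\to\fV$, and each $W\in\cW$
descends. The same holds for $\cX$.
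\item The tangent complex $T_\fY$ pulls back to $\cO^N\to T_\cY$, where the map is
given by the vector fields $\Delta^{2c+1}\partial/\partial\varphi_i$.
\item Two arcs in $\fV$, not contained in $\fD$, that are isomorphic modulo
$\Delta^{2c+1}$ are isomorphic.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $c$ so that $\Delta^c$ annihilates $\Omega_{V/\bA^N}$ and the fields
$\Delta^c\partial/\partial\varphi_i$ are regular on $V$, $\cX$ and $\cY$. For maps
$v,v':S\to V$ with $\Delta(v)$ a nonzerodivisor, write $v\sim v'$ if
$\Delta(v')/\Delta(v)$ is a unit and
\[
\varphi(v')\equiv\varphi(v)\bmod\Delta(v)^{2c+1},\qquad
v'\equiv v\bmod\Delta(v)^{c+1}.
\]
This is an equivalence relation. It is represented by an affine scheme $\cG$ of finite
type. Its ring is obtained from $\cO(V\times V)$ by adjoining the corresponding
fractions inside $\cO(U\times U)$.

Put $\xi=(\varphi(v')-\varphi(v))/\Delta(v)^{2c+1}$. We claim that
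$(v,\xi):\cG\to V\times\bA^N$ is \'etale. This is clear over $U$. A derivative
$\partial_\varphi^Ih$ of a regular function lies in $\Delta^{-c|I|}\cO$. Hence the
Taylor series
\begin{equation}\label{e:taylor}
h\longmapsto\sum_I\Delta^{(2c+1)|I|}\,\xi^I\,\partial_\varphi^Ih/I!
\end{equation}
converges $\Delta$-adically. Over any $\Delta$-adically complete ring without
$\Delta$-torsion, it produces a $v'\sim v$ with prescribed $v$ and $\xi$. This $v'$ is
unique: the ideal $\mathfrak a$ generated by the differences of two solutions satisfies
$\Delta^c\mathfrak a\subset\mathfrak a^2\subset\Delta^{c+1}\mathfrak a$, so it is zero.
Thus $(v,\xi)$ is an isomorphism on completions along $\Delta=0$, which proves the
claim.

Both projections $\cG\to V$ are therefore smooth, and $\cG$ is a groupoid. Put
$\fV=[V/\cG]$. Along $\Delta=0$ we have $v'=v$, and composition adds the vectors $\xi$.
This gives (1).

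The two pullbacks of $\cY$ to $\cG$ are smooth and agree over $U\times U$.
Formula~\eqref{e:taylor}, applied on \'etale charts of $\cY$, extends this
identification to the completion along $\Delta=0$. So it extends to a morphism, and by
symmetry to an isomorphism, which is the identity over $\Delta=0$. The cocycle condition
holds because a map from a normal stack to a separated Deligne--Mumford stack is
determined by its restriction to a dense open set. This gives (2) and (3).

For (4), lift both arcs to $V$, and extend the given isomorphism to an arc in $\cG$ by
smoothness. We are left with two arcs in $V$ that agree modulo $\Delta^{2c+1}$, and
these are equivalent by definition.
\end{proof}

\subsection{Moduli spaces}
Let $\cZ$ be the stack of maps $v:\PP^1\to\fV$ with $v(\infty)\notin\fD$. It is
algebraic and locally of finite type, as is any stack of maps from a proper curve to a
stack of finite type with affine diagonal \cite{HR}. The \emph{degree} and
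\emph{support} of $v$ are those of the divisor $v^*\fD\subset\bA^1$. The torus
$\TT=T\times\CC^*$ acts on $\cZ$. Its second factor rotates the coordinate $s$, and has
weight $z$ on $T_0\PP^1$.

\begin{lemma}
The part of $\cZ$ of degree $d$ is a separated algebraic space of finite type.
\end{lemma}

\begin{proof}
An isomorphism between two maps is a section of an affine morphism, and it is unique
away from the supports. So there are no automorphisms. The valuative criterion of
separatedness follows from Hartogs' theorem on $\PP^1$ over a discrete valuation ring.

Let $S$ be the scheme of finite type parametrizing a monic polynomial $g$ of degree
$d$, a map $\bar v:\{g^n=0\}\to V$, and a unit $\epsilon$ with
$\Delta(\bar v)=\epsilon g$. Since $U$ is smooth, Elkik's lemma
\cite[Proposition~5.4.13]{GR} applies. It says that, for $n$ larger than a constant
depending only on $V,\Delta,c$, the map $\bar v$ agrees modulo $g^{2c+1}$ with a map
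defined on an \'etale neighborhood of $\{g=0\}\subset\bA^1_S$. Glue this map to the
constant map to $\fV\setminus\fD$. We obtain a morphism $S\to\cZ$, which is onto the
part of degree $d$ by Proposition~\ref{p:newton}(4).
\end{proof}

A \emph{stable lift} of $v\in\cZ$ is a genus zero twisted stable map
$u:C\to\PP^1\times_\fV\fY$ of degree one over $\PP^1$. For each $W\in\cW$, take the
functorial resolution of singularities of the descended stack. A \emph{$W$-marking} is
a marking together with a lift of its evaluation to this resolution. A $\cY$-marking is
an untwisted marking with no condition.

For $W\in\cW\cup\{\cY\}$, let $\cM(W)$ parametrize stable lifts with one
distinguished $W$-marking over $0\in\PP^1$, and any number of unordered further
markings of types in $\cW$. Let $\cZ^\times\subset\cZ$ be the open set where the
support misses $0$. Define $\cM^\times$ over $\cZ^\times$ in the same way, without the
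distinguished marking.

Once we fix the degree, the types of the markings and the vector
$n(u)=(\deg u^*E_i)_i$, the projection $\pi$ to $\cZ$ or $\cZ^\times$ is proper and of
Deligne--Mumford type. This is the properness of spaces of twisted stable maps
\cite{AV}.

We give all mapping stacks their natural derived structures. We use these only to
obtain compatible obstruction theories. The derived pushforward of $\cO_C$ to $\PP^1$
is $\cO_{\PP^1}$, so a factorization of $C\to\fV$ through $\PP^1$ deforms uniquely.
Hence the stack of stable lifts is \'etale over the stack of maps from parametrized
twisted curves to the smooth stack $\fY$. It follows that $\cM(W)$ and $\cM^\times$ have
perfect obstruction theories. With further markings of types $W_i$, the virtual
dimension of $\cM(W)$ is
\begin{equation}\label{e:vd}
\deg u^*T_\fY+\sum_i(1-\deg[W_i])-\deg[W].
\end{equation}
If $C$ is irreducible, then $u^*T_\fY$ is a torsion sheaf by
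Proposition~\ref{p:newton}(3). Therefore
\begin{equation}\label{e:H1}
H^1(C,u^*T_\fY\otimes\mathcal L)=0\quad\text{for every line bundle $\mathcal L$.}
\end{equation}
In particular the obstructions vanish where $C$ is irreducible.

Away from its support, $v$ maps to a point. So two maps with disjoint supports glue
uniquely. The gluing map $(\cZ\times\cZ^\times)_{\rm disj}\to\cZ$ is \'etale, being a
base change of the addition of disjoint divisors. Contracted components and further
markings lie over the support. Hence the pullback of $\cM(W)$ along the gluing map is
$(\cM(W)\times\cM^\times)_{\rm disj}$, and similarly for $\cM^\times$. These
identifications are Zariski gluings of curves and maps. They are therefore equivariant,
associative, symmetric, and compatible with derived structures.

We call any pair $(\cF,\cF^\times)$ over $(\cZ,\cZ^\times)$ with such identifications a
\emph{factorization pair}. Let $\cF_0\subset\cF$ be the locus with support contained in
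$\{0\}$. Let $\cF_1\subset\cF^\times$ be the locus whose support is exactly one point.

\subsection{Cycles}\label{ss:cycles}
On a stack with a $\TT$-action, a \emph{cycle} is a $\CC[\lambda,z]$-linear combination
of $\TT$-invariant points $w$, that is, of invariant integral closed substacks. A
\emph{relation} is a combination of pairs $(w,h)$, where $h\neq0$ is a rational
eigenfunction on the closure of $w$. We impose $(w,hh')=(w,h)+(w,h')$. If $h$ takes
values in the representation of weight $\chi$, put
\[
\bd(w,h)=\operatorname{div}h-\chi[w].
\]
This cycle is zero in the equivariant Chow group. We call both cycles and relations
\emph{chains}. They have smooth pullbacks and Deligne--Mumford proper pushforwards,
which commute with $\bd$. We allow sums that are finite on each piece of finite type.

\begin{lemma}\label{l:homotopy}
Let $\mathcal S$ be a $\TT$-stack of finite type whose stabilizers have unipotent
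identity components. Let $\mathcal E\to\mathcal S$ be an equivariant torsor under a
vector bundle stack. Then each invariant point $w$ of $\mathcal E$ is the sum of a
cycle pulled back from $\mathcal S$ and a cycle $\bd\eta$. Both the pulled back cycle
and $\eta$ can be taken homogeneous, and supported over the closure of the image of
$w$.
\end{lemma}

\begin{proof}
By noetherian induction it suffices to work over the residual gerbe of
$[\mathcal S/\TT]$ at the image of $w$. Taking norms, we may pass to a finite \'etale
cover. So assume that this gerbe is $BH$, with $H$ a split connected solvable group
over a field. By the hypothesis on stabilizers, each character of $H$ has a multiple
coming from $\TT$.

Over $BH$ our torsor is a gerbe over $[\bA^n/H]$, for an affine action of $H$. The
gerbe changes neither points nor functions. By the Lie--Kolchin theorem there is an
equivariant affine projection $\bA^n\to\bA^{n-1}$. If $w$ is not the generic point of
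its fiber, it is cut out in that fiber by a unique monic irreducible polynomial. By
uniqueness this polynomial is an eigenfunction. The boundary of the resulting relation
is $[w]$ plus a cycle pulled back from $\bA^{n-1}$. Now induct on $n$.
\end{proof}

Let $(\cF,\cF^\times)$ be a factorization pair. Stratify $\cF$ by the number $j$ of
nonzero points of the support. Then $(\cF_0\times\cF_1^j)_{\rm disj}$ is an
$S_j$-torsor over the $j$th stratum. Suppose we are given a chain $\nu$ on $\cF_0$ and
chains $\mu_1,\dots,\mu_j$ on $\cF_1$, at most one of them a relation. Let
$\nu\mu_1\cdots\mu_j$ be the chain on the $j$th stratum whose pullback is
\[
\sum_{\sigma\in S_j}\nu\times\mu_{\sigma(1)}\times\dots\times\mu_{\sigma(j)}.
\]
Write $\nu e^\mu=\sum_j\nu\mu^j/j!$, and define $e^\mu$ on $\cF^\times$ likewise.

Gluing pulls $\nu e^\mu$ back to $\nu e^\mu\times e^\mu$, and $e^\mu$ back to
$e^\mu\times e^\mu$. Conversely, suppose a pair of cycles on $\cF$ and $\cF^\times$
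behaves in this way, and the second equals $1$ in degree zero. Restricting to the
strata shows that the pair is $(\nu e^\mu,e^\mu)$, where $\nu$ and $\mu$ are its parts
on $\cF_0$ and $\cF_1$.

For a relation $\eta$ on $\cF_i$, let $\bd_\mu\eta$ be the part of $\bd(\eta e^\mu)$
lying on $\cF_i$. If $\eta$ lies over degree $d$, then $\bd_\mu\eta-\bd\eta$ lies over
degrees greater than $d$.

\begin{lemma}\label{l:local}
If $\eta$ is a relation on $\cF_0$, then $\bd(\eta e^\mu)=(\bd_\mu\eta)e^\mu$. If
$\eta$ is a relation on $\cF_1$, then
\[
\bd(\nu\eta e^\mu)=(\nu'+\nu\,\bd_\mu\eta)\,e^\mu,
\]
where $\nu'$ is the part of the left side lying on $\cF_0$.
\end{lemma}

\begin{proof}
We prove the second formula; the first is similar. Pull $\nu\eta e^\mu$ back along the
\'etale map $(\cF\times(\cF^\times)^j)_{\rm disj}\to\cF$. We get
$\nu\eta e^\mu\times(e^\mu)^{\times j}$, plus $j$ terms in which $\eta$ sits in one of
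the last $j$ factors. The operator $\bd$ commutes with this pullback, and acts only on
the factor containing $\eta$. So the part of the result on $\cF_0\times\cF_1^j$ is
\[
\nu'\times\mu^{\times j}
+\sum\nu\times\mu\times\dots\times\bd_\mu\eta\times\dots\times\mu .
\]
This is the claimed formula on the $j$th stratum.
\end{proof}

To \emph{flow along} a relation $\eta$ on $\cF_1$ means to solve
\[
\frac{d\mu}{d\epsilon}=\bd_\mu\eta,\qquad\frac{d\nu}{d\epsilon}=\nu'
\]
from $\epsilon=0$ to $\epsilon=1$. The right sides over degree $d$ involve only smaller
degrees. So the solution exists, and is polynomial in $\epsilon$ in each degree. By
Lemma~\ref{l:local}, \emph{flowing does not change the Chow class of $\nu e^\mu$}.

\subsection{Twisted arcs}
A geometric point $w$ of $\cZ$ has a unique representable lift $u_w$ to $\fY$ with
irreducible domain. For an invariant point $w$, put
\[
\br w=y^{n(u_w)}[w],\qquad \deg\br w=\deg u_w^*T_\fY-\dim w .
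\]
A relation supported at $w$ is weighted in the same way, and has degree one larger. If
$u$ is any stable lift of $w$ whose contracted components have class $\beta$, then
\begin{equation}\label{e:bubble}
y^{n(u)}[w]=Q^\beta\br w,\qquad \deg u^*T_\fY=\deg u_w^*T_\fY-K_\cY\cdot\beta .
\end{equation}
From now on $\pi_*$ includes the weight $y^{n(u)}$. A cycle on $\cZ_0$ or $\cZ_1$ is
\emph{admissible} if it is a homogeneous sum $\sum c_w\br w$, with $c_w\in\Lambda$
tending to zero. Admissible relations are defined in the same way.

For $W\in\cW\cup\{\cY\}$, let $w_W\in\cZ_0$ be the class of the generic twisted arc
centered on $W$. Thus $w_\cY$ is the constant map. For $W\in\cW$, let
$w_W^\times\in\cZ_1$ be the generic translate of $w_W$. Put
\[
\mu_0=\mu_0^\cY=\sum_D\br{w_D^\times},
\]
where $D$ runs over the components of $\{\Delta=0\}\subset\cY$.

\begin{lemma}\label{l:arcs}
\begin{enumerate}
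\item For $w$ in $\cZ_0$ or $\cZ_1$, $\deg\br w$ tends to infinity with the degree of
the divisor $w^*\fD$.
\item If $\nu,\mu,\eta$ are admissible, with $\deg\mu=0$, then so are $\bd_\mu\eta$ and
$\nu'$.
\item Modulo $\fm$ and the image of $\bd_{\mu_0}$, each $\br w$ with $w\in\cZ_0$ is a
$\CC[\lambda,z]$-combination of the $\br{w_W}$. Likewise, each $\br w$ with
$w\in\cZ_1$ is a $\CC[\lambda]$-combination of the $\br{w^\times_W}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\overline\cM$ be the stack of stable lifts with a single unconstrained marking
over $0$. Let $\cM^\circ\subset\overline\cM$ be the locus where $C$ is irreducible. It
has no automorphisms and maps injectively to $\cZ$ on geometric points. By stability,
$\beta\ne0$ on $\overline\cM\setminus\cM^\circ$.

Let $J_n$ be the stack of representable maps to $\fY$ from the $n$th infinitesimal
neighborhood of the marking. Then $J_0$ is the cyclotomic inertia stack, whose invariant
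points are indexed by $\cW\cup\{\cY\}$. Each map $J_{n+1}\to J_n$ is a torsor under a
vector bundle stack, and we identify chains with their pullbacks along it. By
\eqref{e:H1}, the restriction map $j:\cM^\circ\to J_n$ is smooth.

Let $\gamma$ be a point of $J_n$. Every twisted jet extends to an arc on which
$\Delta\ne0$. So after increasing $n$, we may assume that $\Delta$ has finite order $d$
along $\gamma$, and that $\gamma$ determines the arc modulo $\Delta^{2c+1}$. By
Proposition~\ref{p:newton}(4), the open part of $j^{-1}(\gamma)$ lying over degree $d$
is then a single point. Call its image $w(\gamma)\in\cZ_0$. Every point of $\cZ_0$
arises in this way, and $w(W)=w_W$.

(1) By Riemann--Roch, $\deg\br{w(\gamma)}$ is the codimension of $\gamma$ plus the age
of its sector. Suppose that the decreasing loci $\{\operatorname{ord}\Delta\ge d\}$ had
bounded codimension. Their finite sets of components of least codimension would then
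stabilize. This would give a point $\gamma$ of infinite order, which is impossible.
Passing from $\cZ_0$ to $\cZ_1$ changes dimensions by one.

(2) Suppose $w$ specializes to $w'$. Mark the twisted points of $u_w$, take the stable
limit, and apply \eqref{e:bubble}. This shows that $\bd$ is homogeneous and has
coefficients in $\Lambda$ with respect to the $\br w$. In $\bd_\mu\eta$ and $\nu'$, each
monomial $Q^\beta x^b$ occurs with finitely many points over each degree $d$.
Homogeneity bounds $\deg\br w$ for these points, so (1) bounds $d$.

(3) Extend $\gamma\mapsto\br{w(\gamma)}$ to a map $\xi\mapsto\xi^\flat$ on chains, by
pulling back functions. By \eqref{e:H1}, a generic untwisted map $\PP^1\to\fY$ meets the
components $D$ transversally at general points. So the fundamental cycle of the space
of such maps pushes forward to $e^{\mu_0}$. Since $j$ ignores whatever is glued away
from $0$, we get $\pi_*j^*\xi=\xi^\flat e^{\mu_0}$.

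Now let $\eta$ be a relation on $J_n$. Compute $\bd(j^*\eta)$ on $\overline\cM$ and push
forward. The terms outside $\cM^\circ$ have $\beta\ne0$, so
\[
\bd_{\mu_0}(\eta^\flat)\equiv(\bd\eta)^\flat\mod\fm .
\]
The claim for $\cZ_0$ follows by applying Lemma~\ref{l:homotopy} to the tower
$J_n\to\dots\to J_0$.

For $\cZ_1$, let the marking move in $\Gm$ and replace $J_n$ by $J_n\times\Gm$. Use only
chains lying over $\fD$, so that $\pi$ is proper on their closures. The same argument
applies. Finally, the coordinate $s$ is an eigenfunction of weight $z$ on $W\times\Gm$
with no zeros or poles. It removes all multiples of $z$.
\end{proof}

\subsection{The virtual class}
Introduce a variable $\tau_W$ of degree $1-\deg[W]$ for each $W\in\cW$, and weight each
further marking of type $W$ by $\tau_W$.

\begin{proposition}\label{p:vir}
There are power series $\mu(\tau)$ and $\nu_W(\tau)$, of degrees $0$ and $\deg[W]$,
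whose coefficients are admissible cycles on $\cZ_1$ and $\cZ_0$ respectively, such that
\[
\pi_*[\cM(W)]^{\rm vir}=\nu_W(\tau)\,e^{\mu(\tau)}
\]
in the equivariant Chow group of $\cZ$. Moreover,
\[
\nu_W(\tau)\equiv\br{w_W}\bmod(Q,\tau),\qquad
\mu(\tau)\equiv\mu_0+\sum_W\tau_W\br{w_W^\times}\bmod(Q,\tau^2).
\]
\end{proposition}

\begin{proof}
The virtual class is the unique class whose pullback to the obstruction bundle stack
$\fE$ is the class of the intrinsic normal cone \cite{BF,Kr}. The stacks $\fE$ over
$\cM(W)$ and $\cM^\times$ form a factorization pair. Intrinsic normal cones commute with
products and with \'etale pullback. So the cycle of the cone has the form $\nu e^\mu$ on
$\fE$, with $\mu$ independent of $W$.

Suppose that $\mu$ is pulled back from $\cM^\times$ over degrees less than $d$. By
Lemma~\ref{l:homotopy}, there is a relation $\eta$ over degree $d$ such that
$\mu+\bd\eta$ is pulled back over degree $d$ as well. Flow along $\eta$, and continue by
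induction on $d$. In the limit $\mu$ is pulled back. Then treat $\nu$ in the same way,
by adding cycles $\bd_\mu\eta$ with $\eta$ on $\fE_0$. By Lemma~\ref{l:local}, the class
of $\nu e^\mu$ has not changed. So the virtual class is represented by a cycle of the
form $\nu e^\mu$ on $\cM(W)$ itself.

Pushforward by $\pi$ respects this form. Homogeneity follows from \eqref{e:vd} and
\eqref{e:bubble}, and admissibility then follows from Lemma~\ref{l:arcs}(1).

Where $C$ is irreducible, the cone is all of $\fE$. So all the modifications can be made
over the closed locus of reducible curves. A reducible stable lift has either
$\beta\ne0$ or at least two markings. This gives the two congruences.
\end{proof}

\subsection{Equivariant volumes}
Let $V_k\to\PP^1$ be the $V$-bundle with transition function $s^k\in T$. Let
$\mathcal A_k$ be the space of its sections passing through $p$ at $\infty$. These are
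the maps $v:\bA^1\to V$ with $s^{-k}\cdot v(s)\to p$ as $s\to\infty$.

The union of $V\times\bA^1$ and $U\times(\PP^1\setminus0)$ is open in $V_k$, and maps
smoothly to $\fV\times\PP^1$. So the induced map $\iota:\mathcal A_k\to\cZ$ has a
perfect relative obstruction theory. It is equivariant for the subgroup
$\{(\zeta^k,\zeta)\}\subset\TT$, on which $\lambda=kz$. The only fixed point of
$\mathcal A_k$ is $s\mapsto s^k\cdot p$. For an equivariant Chow class $\xi$ on $\cZ$,
define by localization
\[
P_k(\xi)=\int_{\mathcal A_k}\iota^!\xi\ \in\CC[z^{\pm1}].
\]
This depends only on the part of $\xi$ over degree $k\deg\Delta$.

\begin{proposition}\label{p:volume}
With $\tau=\sum\tau_W[W]$, we have
\[
P_k\bigl(\nu_W(\tau)e^{\mu(\tau)}\bigr)
=C_k^\cY\,o^*\bJ_\tau([W])\big|_{\lambda=kz}.
\]
\end{proposition}

\begin{proof}
The derived fiber product $\mathcal A_k\times_\cZ\cM(W)$ is the space of marked stable
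sections of the corresponding $\cY$-bundle that pass through $p$ at $\infty$. Virtual
pullback is functorial and commutes with proper pushforward \cite{Ma}. So the left side
is the generating series of the virtual volumes of this space. We compute it by virtual
localization \cite{GP}.

A fixed section consists of $u_0$, possibly with a stable map to $\cY$ attached at $o$
that carries all the markings. The node is untwisted because $u_0$ is. The space of
curves with such a tail is the fiber over $o$ of an evaluation map on the space of
stable maps to $\cY$. The condition on the distinguished marking cancels the motion of
the node. So its virtual normal bundle has two summands.

The first is $\bigoplus_jH^0(\cO(k\omega_j)(-\infty))$, whose Euler class is
$1/C_k^\cY$. The second smooths the node and has Euler class $z-\psi$. On each fixed
component the weight of $-\psi$ is a nonnegative multiple of $\lambda$, because
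$\omega_j\ge0$. So $z-\psi$ is invertible at $\lambda=kz$.

The section with no tail contributes the term $o^*[W]$. Finally,
$\deg u_0^*E_i=o^*E_i/z$ at $\lambda=kz$, which accounts for the factor $y^{E/z}$.
\end{proof}

\subsection{$I$-functions}
We can now attach an $I$-function to any small deformation of $\mu_0$. On $\cZ$ we write
$e^\mu$ for $[w_\cY]e^\mu$.

\begin{theorem}\label{t:mirror}
Let $\mu$ be an admissible cycle of degree zero on $\cZ_1$, with $\mu\equiv\mu_0$ modulo
$\fm$. Then there is an $I$-function $I=\bJ_\tau(\Upsilon)$ of $\cY$ such that
\[
P_k(e^\mu)=C_k^\cY\,o^*I\big|_{\lambda=kz}\qquad\text{for all }k.
\]
If the coefficient of $x_j$ in $\mu$ is $\br{w_W^\times}$, we may take the coefficient
of $x_j$ in $\tau$ to be $[W]$.
\end{theorem}

\begin{proof}
Start with $\nu=[w_\cY]$ and $\tau=0$. We modify $(\nu,\mu,\tau)$ without changing the
class of $\nu e^\mu$. Suppose that $\mu\equiv\mu(\tau)$ modulo $\fm_j$. Applying
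Lemma~\ref{l:arcs}(3) to each monomial gives
\[
\mu-\mu(\tau)\equiv-\bd_{\mu_0}\eta+\sum_W\sigma_W\br{w_W^\times}\mod\fm_{j+1}.
\]
Here $\eta$ and the finitely many $\sigma_W$ are homogeneous with coefficients in
$\fm_j$, and the $\sigma_W$ do not involve $z$. Flow along $\eta$, and add $\sigma_W$ to
$\tau_W$. By Proposition~\ref{p:vir}, we now have $\mu\equiv\mu(\tau)$ modulo
$\fm_{j+1}$. In the limit $\mu=\mu(\tau)$, and $\nu\equiv[w_\cY]$ modulo $\fm$. A term
$x_j\br{w_W^\times}$ needs no relation at the first step, which gives the last
assertion of the theorem.

The same successive approximation on $\cZ_0$ gives
\[
\nu=\sum_W\upsilon_W\nu_W(\tau)+\bd_\mu\eta .
\]
Here the $\upsilon_W\in\Lambda$ tend to zero, $\upsilon_\cY\equiv1$ modulo $\fm$, and the
other $\upsilon_W$ lie in $\fm$. By Lemma~\ref{l:local}, the last term does not affect
the class of $\nu e^\mu$. Put $\Upsilon=\sum\upsilon_W[W]$ and apply
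Proposition~\ref{p:volume}.
\end{proof}

\section{The correspondence}

\subsection{The two $I$-functions terminate}
Our first comparison holds for discrepancies of any sign.

\begin{theorem}\label{t:term}
Let $\cY$ be any model. There are graded variables $t_1,\dots,t_l$, vectors
$n_j\in\QQ^m$, and big $I$-functions $I^\cX$ and $I^\cY$ over the rings
\[
\Lambda_\cX=\CC[\lambda,z][[y,t]],\qquad
\Lambda_\cY=\CC[\lambda,z][[Q,\,y^{-n_1}t_1,\dots,y^{-n_l}t_l]],
\]
with the following property. For each $k$ there is a polynomial
$P_k\in\CC[y,t,z^{\pm1}]$ such that
\[
C_k^\cX\,o^*I^\cX\big|_{\lambda=kz}=P_k=C_k^\cY\,o^*I^\cY\big|_{\lambda=kz}.
\]
\end{theorem}

\begin{proof}
The space $\cZ$ and the functionals $P_k(\cdot)$ are the same for $\cX$ and $\cY$. The
two gradings also agree. Indeed, by Proposition~\ref{p:newton}(3), $\deg u_w^*T_\fY$ is
the degree along $u_w$ of the divisor of
$\bigwedge_i\Delta^{2c+1}\partial/\partial\varphi_i$. This divisor is the pullback of
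the corresponding divisor on $\cX$, minus $\sum\kappa_iE_i$. The difference is the
degree of $y^{n(u_w)}$.

Let $w_1,\dots,w_l\in\cZ_1$ be the points $w_W^\times$ belonging to the chosen bases of
$H(\cX)$ and of $H(\cY)$. Give $t_j$ the degree $-\deg[w_j]$, and put
\[
\mu=\mu_0^\cY+\sum_jt_j[w_j]
=\mu_0^\cX+\sum_iy_i[w_{E_i}^\times]+\sum_jt_j[w_j].
\]
The second equality holds because $\cX$ and $\cY$ agree at the generic points of
nonexceptional divisors. The cycle $\mu$ has finitely many terms, each with nonempty
support. So $P_k=P_k(e^\mu)$ is a polynomial in $y$ and $t$.

Apply Theorem~\ref{t:mirror} to $\cX$ with $x=(y,t)$. Then apply it to $\cY$ with
$x_j=y^{-n_j}t_j$, where $n_j=n(u_{w_j})$. Both $I$-functions are big by the choice of
the $w_j$.
\end{proof}

\subsection{The correspondence for nonnegative discrepancy}

\begin{notation}
Let $r$ be a common denominator for all exponents of $y$. Let $K$, $K^\cX$ and $K^\cY$
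be the graded fields obtained by inverting the nonzero homogeneous elements of
\[
\CC[y^{1/r}],\qquad\CC[[y^{1/r}]],\qquad\CC[[Q]][y^{\pm1/r}]
\]
respectively. Thus $K$ consists of rational functions, and embeds in the other two by
expansion. Put $R=K[[\lambda,z,t]]$, and define $R^\cX$ and $R^\cY$ likewise. Then
$\Lambda_\cX\subset R^\cX$ and $\Lambda_\cY\subset R^\cY$. If all $\kappa_i>0$, a
homogeneous power series in $y$ is a polynomial, so $R^\cX=R\subset R^\cY$.

Let $\Upsilon_\cX\in M_\cX$ and $\Upsilon_\cY\in M_\cY$ be the elements defining the
$I$-functions of Theorem~\ref{t:term}. Let $P$ be the sequence $(P_k)_k$, with $\lambda$
acting on its $k$th term as $kz$. Define
\[
\Pi_\cY(\alpha)=\bigl(C_k^\cY\,o^*\bJ_\tau(\alpha)|_{\lambda=kz}\bigr)_k .
\]
This map takes $\Upsilon_\cY$ to $P$, and $\nabla_\partial$ to $z\partial$. So it takes a
basis of $M_\cY$ to sequences of Laurent polynomials, and it extends linearly to
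$R^\cY\otimes M_\cY$. Define $\Pi_\cX$ on $R^\cX\otimes M_\cX$ in the same way.
\end{notation}

\begin{theorem}\label{t:main}
Assume that $\kappa_i\ge0$ for all $i$.
\begin{enumerate}
\item The quantum $D$-module of $\cX$ is defined over $R$. That is, the $R$-span $\cN$
of $\Upsilon_\cX$ and its iterated covariant derivatives is free, and
$R^\cX\otimes_R\cN=R^\cX\otimes M_\cX$.
\item There is a unique $R^\cY$-linear map
\[
\Theta:R^\cY\otimes M_\cY\longrightarrow R^\cY\otimes_R\cN
\]
that commutes with $\nabla$ and sends $\Upsilon_\cY$ to $\Upsilon_\cX$.
\item The map $\Theta$ is surjective, and its kernel is the kernel of $\Pi_\cY$.
\end{enumerate}
\end{theorem}

The kernel in (3) is defined by the genus zero invariants of $\cY$. This is the sense in
which $\cY$ determines $\cX$ in Theorem~\ref{t:A}. Corollary~\ref{c:rank} follows by
comparing ranks.

\begin{corollary}
If all $\kappa_i\ge0$, then over $R^\cY/(z)$ the quantum cohomology ring of $\cX$ is a
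quotient of the quantum cohomology ring on $H(\cY)$.
\end{corollary}

\begin{proof}
Modulo $z$, the operators $\nabla_\partial$ generate the quantum cohomology ring, since
the $I$-functions are big. Each quantum $D$-module becomes free of rank one over this
ring, with generator $\Upsilon$. Now reduce $\Theta$ modulo $z$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
The sign of the discrepancies is used only in the following lemma.

\begin{lemma}\label{l:inj}
If all $\kappa_i\ge0$, then $\Pi_\cX$ is injective on $R^\cX\otimes M_\cX$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a homogeneous element of the kernel. Substitute
$y_i\mapsto y_i\zeta^{\kappa_i}$, and allow a fixed root of $\zeta$ throughout. By
homogeneity, each $t$-coefficient of $\alpha$ is a Laurent series in $\zeta$ with
coefficients in $K^\cX[\lambda,z]$. Since $\kappa_i\ge0$, the operator $\bJ_\tau$ is a
power series in $\zeta$ and $t$. So $o^*\bJ_\tau(\alpha)$ is a well-defined series in
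$\zeta$ and $t$.

After clearing a denominator, each of its coefficients is a power series in $y^{1/r}$
over $\CC[\lambda,z^{\pm1}]$. These vanish on infinitely many lines $\lambda=kz$. Hence
\begin{equation}\label{e:zero}
o^*\bJ_\tau(\alpha)=0 .
\end{equation}

Now set $\lambda=1$. After rescaling the twisted sectors, the Chen--Ruan ring of $\cX$
is the center of $\CC[G]$, which is semisimple. A semisimple quantum connection splits
formally in $z$ into pieces of rank one \cite{Gi2}. Precisely, there are a basis
$\{e_\rho\}$ over $\CC[[y,t,z]]$ and series $u_\rho\in\CC[[y,t]]$ with $u_\rho(0)=0$,
such that
\[
\nabla_\partial e_\rho=(\partial u_\rho)\,e_\rho ,
\]
and $e_\rho|_{z=0}$ is a unit multiple of a primitive idempotent. It follows that
$o^*\bJ_\tau(e_\rho)=\gamma_\rho(z)\exp(u_\rho/z)$ for some $\gamma_\rho\in\CC[[z]]$.
The coefficient of the identity in a primitive central idempotent of $\CC[G]$ is
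$(\dim\rho)^2/|G|$. Therefore $\gamma_\rho(0)\ne0$.

Let $O$ be the localization of $\CC[[y^{1/r},z]]$ at the prime $(z)$, and put
$B=O((\zeta))[[t]]$. The coordinates of $\alpha$ in the basis $\{e_\rho\}$ lie in $B$.
By \eqref{e:zero}, it remains to show that the series $\exp(u_\rho/z)$ are linearly
independent over $B$. We work in the domain $F((\zeta))[[t]]$, where $F$ is the fraction
field of $\CC((z))[[y^{1/r}]]$.

Take a shortest nontrivial relation $\sum b_\rho\exp(u_\rho/z)=0$, and two indices
$\rho\ne\sigma$ that occur in it. Applying $z\partial$ with $\partial=\partial_{t_j}$
gives a second relation. It is proportional to the first, so
\[
z\,(b_\rho\,\partial b_\sigma-b_\sigma\,\partial b_\rho)
=b_\rho b_\sigma\,\partial(u_\rho-u_\sigma).
\]
Since $I^\cX$ is big, we can choose $j$ with $\partial(u_\rho-u_\sigma)\ne0$. The
element $z$ is prime in $B$, and $\bigcap_nz^nB=0$. The left side is divisible by a
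higher power of $z$ than the right side, which is a contradiction.
\end{proof}

We also need a simple descent argument. Let $K'$ be $K^\cX$ or $K^\cY$. Choose a
homogeneous basis of $K'$ over $K$ that contains $1$, and let $\ell:K'\to K$ run over the
coordinate functions. Apply $\ell$ coefficientwise to series in $\lambda,z,t$. Let $D^b$
run over the monomials in $zy_i\partial_{y_i}$ and $z\partial_{t_j}$. Each $D^bP_k$ is a
polynomial, so for finite sums with $a_b\in K'[[\lambda,z,t]]$,
\begin{equation}\label{e:descent}
\sum_ba_bD^bP=0\quad\Longrightarrow\quad\sum_b\ell(a_b)D^bP=0\ \text{ for all }\ell .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $D_1,\dots,D_h$ be monomials that, applied covariantly to $\Upsilon_\cX$, give a
basis of $M_\cX$. By Lemma~\ref{l:inj}, the $D_jP$ are linearly independent over
$R^\cX$, and each $D^bP$ is an $R^\cX$-combination of them. Apply \eqref{e:descent} with
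$\ell(1)=1$. By uniqueness, the coefficients of this combination lie in $R$. This
proves (1), and shows that $\Pi_\cX$ identifies $\cN$ with $\bigoplus_jR\,D_jP$.

By \eqref{e:descent} again, the $D_jP$ remain independent over $R^\cY$. So
$R^\cY\otimes_R\cN$ is identified with the $R^\cY$-span of all the $D^bP$. Since $I^\cY$
is big, Theorem~\ref{t:term} shows that this span is the image of $\Pi_\cY$. We take
$\Theta=\Pi_\cY$ under this identification. It is unique because the covariant
derivatives of $\Upsilon_\cY$ generate $M_\cY$.
\end{proof}

\subsection{Asymptotic expansion}
Set $z=1$ and $y_i=\theta_iq^{-a_i}$, where $(\lambda,\theta_1,\dots,\theta_m)$ is a very
general point of $\CC^{m+1}$. Then $q=0$ is the large radius point of $\cY$, and
$q=\infty$ is the orbifold point. As in \cite{AS1}, statements about convergence and
asymptotics refer to each Taylor coefficient in $t$.

\begin{theorem}\label{t:asymp}
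Assume that $-K_\cY$ is $f$-nef. Then there is a surjective linear map
$L:H(\cY)|_\lambda\to H(\cX)|_\lambda$ such that $L\cdot I^\cY$ converges for small
$q\ne0$, continues meromorphically to a sector at infinity, and satisfies
\[
L\cdot I^\cY\sim I^\cX\qquad\text{as }q\to\infty
\]
in that sector. The direction of the sector may be prescribed.
\end{theorem}

\begin{proof}
By the negativity lemma \cite[Lemma~3.39]{KM}, an exceptional divisor whose negative is
$f$-nef is effective. So all $\kappa_i\ge0$.

Let $\mathcal J$ be the set of operators $\sum a_bD^b$, with
$a_b\in K[\lambda,z][[t]]$, that annihilate $P$. Let $\cP$ be the vector space over
$\CC(y^{1/r},\lambda,z)$ with generators $D^b$ and relations $\mathcal J|_{t=0}$. Left
multiplication by the $zy_i\partial_{y_i}$ makes $\cP$ a differential module. By
Lemma~\ref{l:inj}, $\mathcal J$ annihilates $\Upsilon_\cX$. Hence
$D^b\mapsto D^bI^\cX|_{t=0}$ is a formal solution of $\cP$.

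Now let $D_1,\dots,D_h$ be monomials giving a basis of $M_\cY[y^{\pm1/r}]$. Write
$D^bI^\cY=\sum_jB_{bj}D_jI^\cY$, with $B_{bj}\in\Lambda_\cY[y^{\pm1/r}]$. Since
$\deg Q^\beta\ge0$, homogeneity gives $B_{bj}\in K^\cY[\lambda,z][[t]]$. The operator
$D^b-\sum_jB_{bj}D_j$ annihilates $P$. By \eqref{e:descent}, its restriction to $t=0$ is
a finite $K^\cY$-combination of elements of $\mathcal J|_{t=0}$. So $\cP$ has finite
dimension, and after extending scalars it is a quotient of $M_\cY|_{t=0}$.

Only countably many denominators occur, so we may restrict to our very general curve.
There $\cP$ becomes a differential equation over $\CC(q)$. Over $\CC((q))$ it is a
quotient of a connection with a logarithmic pole, so $q=0$ is a regular singular point.
Each analytic solution is therefore a convergent series in powers of $q$ and $\log q$.
It pulls back to a formal solution of $M_\cY$, that is, to a constant linear form applied
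to $\bJ_\tau$. Thus every vector-valued analytic solution of $\cP$ has the form
$D^b\mapsto L\cdot D^bI^\cY|_{t=0}$.

At $q=\infty$ we use the main asymptotic existence theorem \cite[Chapter~7]{PS}. It says
that a formal power series solution of a meromorphic linear system is the asymptotic
expansion of an analytic solution, on a small sector around any given ray. Applying it
to the solution defined by $I^\cX$ gives $L$. The coefficients of $I^\cX$ span
$H(\cX)|_\lambda$, so $L$ is surjective.
\end{proof}

Unlike $\Theta$, the map $L$ is determined only up to solutions whose asymptotic
expansion in the sector is zero.

\subsection{A partial correspondence for nonpositive discrepancy}
We keep the specialization of the previous subsection.

\begin{theorem}\label{t:neg}
Assume that $\kappa_i\le0$ for all $i$. Then there is a linear form $L$ on
$H(\cX)|_\lambda$ such that $L\cdot I^\cX$ converges for large $q$, continues
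meromorphically to a sector at $q=0$, and satisfies
\[
L\cdot I^\cX\sim o^*I^\cY\qquad\text{as }q\to0 .
\]
\end{theorem}

\begin{proof}
Define $\mathcal J$ and $\cP$ as before. Now $\deg y_i\ge0$, so
$\Lambda_\cX\subset K^\cX[\lambda,z][[t]]$. The previous argument, with $\cX$ in place
of $\cY$, shows that $\cP$ has finite dimension. It also shows that every analytic
solution of $\cP$ comes from a linear form applied to $I^\cX$.

Apply an operator of $\mathcal J$ to $o^*I^\cY$, take a $t$-coefficient, and clear
denominators. The result is $o^*y^{E/z}$ times a series whose coefficients are rational
in $\lambda$ and $z$. By Theorem~\ref{t:term}, they vanish on infinitely many lines
$\lambda=kz$, so they are zero. Thus $o^*I^\cY$ defines a formal solution of $\cP$ at
$q=0$. It is a power of $q$ times a Laurent series, so the asymptotic existence theorem
applies to it.
\end{proof}

To replace $o^*I^\cY$ by $I^\cY$ here, it would suffice to prove that $\Pi_\cY$ is
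injective on $K^\cY[\lambda,z][[t]]$-combinations of elements of $M_\cY$. We have not
proved this.

\end{document}
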